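\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[width=5.7in,height=8.5in,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Nm}{\operatorname{Nm}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The spectral gap of $K$-Apollonian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

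\begin{document}

\begin{abstract}
Stange attached to each imaginary quadratic field $K\neq\QQ(\sqrt{-3})$ a family of integral circle packings and a thin group of symmetries. For all but finitely many $K$, we prove unconditionally that the congruence covers of this group have an asymptotically optimal spectral gap: for every $\varepsilon>0$, the whole congruence tower has only finitely many Laplace eigenvalues below $1-\varepsilon$. This is the asymptotic form of Selberg's eigenvalue conjecture. At prime level $p$ we show that the first eigenvalue above the base is $1-(36+o(1))/(\pi^2|\Delta|p)$, where $\Delta$ is the discriminant. An eigenvalue of this size comes from the Legendre symbol of the curvature, and produces a bias in the curvatures modulo $p$. We also find the asymptotic size of the Hausdorff dimension of the packings.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\neq\QQ(\sqrt{-3})$ be an imaginary quadratic field of discriminant $\Delta$, and write $\OK=\ZZ[\tau]$, where $\Im\tau>0$ and $\Re\tau\in\{0,1/2\}$. The images of $\widehat\RR$ under the Bianchi group $\PSL_2(\OK)$ make up the \emph{Schmidt arrangement} of $K$. Stange \cite{Stange} decomposed this arrangement into \emph{$K$-Apollonian packings}, which for $K=\QQ(i)$ are the classical integral Apollonian circle packings. Each is a M\"obius image of the orbit of $\widehat\RR$ under
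\[
 \Gamma=\langle \PSL_2(\ZZ),V\rangle,\qquad V(z)=\tau-z .
\]
Up to conjugation by $z\mapsto-z$, this is the weak $K$-Apollonian group of \cite[Section 9]{Stange}. It is shown there that $\Gamma$ is \emph{thin}, meaning Zariski dense but of infinite covolume, and that its limit set has Hausdorff dimension $\delta_K>1$.

After division by $\sqrt{|\Delta|}$, the curvatures in such a packing are integers, called \emph{reduced curvatures}. One would like to know which integers occur, and how they are distributed. Almost all integers allowed by congruences do occur \cite{BK,FSZ}, although infinitely many may be excluded by reciprocity laws \cite{HKRS}. The positive results, like the affine sieve, depend on a spectral gap which is uniform over the congruence subgroups of $\Gamma$. The purpose of this paper is to determine that gap.

For a non-zero ideal $\fq\subset\OK$, let $\Gamma(\fq)$ be the intersection of $\Gamma$ with the principal congruence subgroup of $\PSL_2(\OK)$ of level $\fq$, and put $X(\fq)=\Gamma(\fq)\backslash\HH^3$. The spectrum of the Laplacian on $X(\fq)$ consists of $[1,\infty)$ and finitely many eigenvalues below $1$. The least of these is the simple \emph{base eigenvalue} $\delta_K(2-\delta_K)$. Write $\lambda_1(\fq)$ for the next point of the spectrum. Thus $\lambda_1(\fq)\le1$, and the literal analogue of Selberg's eigenvalue conjecture would be that equality holds.

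\begin{theorem}\label{thm:main}
There is an absolute constant $\Delta_0$ such that the following hold whenever $|\Delta|\ge\Delta_0$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is an ideal $\fq_0\ne0$ such that, for all $\fq$, every eigenfunction on $X(\fq)$ with eigenvalue less than $1-\varepsilon$ is invariant under $\Gamma(\fq_0)$. In particular, the number of such eigenvalues is bounded independently of $\fq$.
\item If $\OK/\fq$ is a cyclic group, then $\lambda_1(\fq)=1$.
\item As the rational prime $p$ tends to infinity,
\[
 \lambda_1(p)=1-\frac{36}{\pi^2|\Delta|\,p}\left(1+O_K(p^{-1/50})\right).
\]
\end{enumerate}
\end{theorem}

So the eigenvalues which are new at level $\fq$ tend to $1$, the largest possible limit. The constant in (3) has a geometric meaning.

\begin{theorem}\label{thm:dim}
We have
\[
 \delta_K=1+\frac{6}{\pi\sqrt{|\Delta|}}+O(|\Delta|^{-3/4}).
\]
\end{theorem}

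An eigenvalue as in Theorem \ref{thm:main}(3) can be seen in the curvatures. Write $b(C)$ for the reduced curvature of a circle $C$.

\begin{theorem}\label{thm:bias}
Let $|\Delta|\ge\Delta_0$. For each sufficiently large prime $p$, there are a real number
\[
 s_p=1+\frac{6+O_K(p^{-1/50})}{\pi\sqrt{|\Delta|\,p}}
\]
and infinitely many non-congruent bounded $K$-Apollonian packings $\mathcal P$ for which
\[
 \sum_{C\in\mathcal P}\left(\frac{b(C)}{p}\right)b(C)^{-s}
\]
continues meromorphically to $|s-1|<1/10$, and has $s_p$ as its only pole there with $\Re s>1$. Consequently the sum of the Legendre symbols over the circles with $b(C)\le n$ is $\Omega(n^{s_p})$.
\end{theorem}

Uniform spectral gaps for thin groups are now available in great generality, through the expansion method of Bourgain and Gamburd \cite{BG}; see Bourgain, Gamburd and Sarnak \cite{BGS}, and Sarkar \cite{Sarkar} for the most recent results. That method does not identify the size of the gap. Gamburd \cite{Gamburd} and Magee \cite{Magee} give explicit gaps when the limit set has large dimension, by adapting the argument of Sarnak and Xue \cite{SX}. Lutsko \cite{Lutsko} recently proved Oh's limit multiplicity conjecture, which says here that the number of eigenvalues below $1-\varepsilon$ is of smaller order than the degree of the cover. For the full symmetry group of the classical packing, Kelmer, Kontorovich and Lutsko \cite{KKL} showed that the gap is maximal at level one.

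Asymptotically optimal gaps are known for random covers of hyperbolic surfaces \cite{HM}. We know of no earlier Zariski dense Kleinian group with $\delta>1$, thin or arithmetic, for which they have been established along the congruence tower. For the Bianchi group itself, the bound of Blomer and Brumley \cite{BB} gives $\lambda_1\ge 975/1024$.

The only automorphic input to our proof is Selberg's bound $3/16$ for $\PSL_2(\ZZ)$. The idea of obtaining a gap for a packing group from its modular subgroups goes back to Varj\'u's appendix to \cite{BK}, and is also used in \cite{FSZ}. Our starting point is that the circle $\widehat\RR$ has dimension $1$, exactly the threshold for producing an eigenvalue in $\HH^3$. When $|\Delta|$ is large, tangent circles interact weakly, and Selberg's bound shows that only vectors fixed by $\PSL_2(\ZZ)$ can be pushed over this threshold. We make this precise in Sections \ref{sec:transfer} and \ref{sec:eigen} with a transfer operator. For the trivial representation, the argument is in the spirit of Soares' work on Hecke groups of large cusp width \cite{Soares}. Sections \ref{sec:modp}--\ref{sec:prime} control the remaining vectors using the geometry of circles modulo $p$, and Section \ref{sec:curv} treats curvatures.

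We do not prove the local-to-global conjecture, in its original or corrected form. The constant $\Delta_0$ has not been computed, and the results do not cover the classical case $K=\QQ(i)$.

\section{Notations}

We regard $\Gamma$ as a group of matrices of determinant $\pm1$, modulo $\pm I$. Put
\[
 H=\PSL_2(\ZZ),\quad T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
 V=\begin{pmatrix}-1&\tau\\0&1\end{pmatrix},\quad
 J=\begin{pmatrix}-1&0\\0&1\end{pmatrix},
\]
and let $U=\langle T\rangle$ and $\Gamma_\infty=U\cup UV$. Note that $V^2=1$ and $VTV=T^{-1}$. We write $\Lambda$ for the limit set, $\delta=\delta_K$, $\Nm$ for the norm of $K$, and $\|\gamma\|$ for the Frobenius norm. Set
\[
 y=\Im\tau=\frac{\sqrt{|\Delta|}}2,\qquad \eta=\frac{3}{\pi y}=\frac{6}{\pi\sqrt{|\Delta|}} .
\]
For a complex variable $s$ we always write
\[
 \sigma=\Re s,\qquad \kappa=s-1,\qquad \DD=\{s:|\kappa|\le 1/10\},
\]
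so that $s(2-s)=1-\kappa^2$. Points of $\HH^3\cup\CC$ are written $x=(z,t)$, with $z=u+iv$ and $t\ge0$.

A \emph{congruence representation} is a finite-dimensional unitary representation $(\rho,E)$ of some $\Gamma/\Gamma(\fq)$. Two examples are the trivial character $1$ and $\det$. Let $P$ be the orthogonal projection onto the space $E^H$ of $H$-fixed vectors, and put
\[
 \omega(\gamma)=P\rho(\gamma)P\in\operatorname{End}(E^H).
\]
The operator $\omega(V)$ is self-adjoint.

{\bf From now on, $y$ exceeds a sufficiently large absolute constant.} Implied constants are absolute in Sections \ref{sec:transfer}--\ref{sec:modp}, and may depend on $K$ afterwards. They never depend on $\rho$ or $p$.

\section{Preliminaries}

We begin with the structure of $\Gamma$. Let $\gamma=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)\in H\setminus U$. For $x=(u+iv,t)$, put
\[
 x^*=u+i\sqrt{v^2+t^2},\qquad j=j(\gamma,x)=|cx^*+d|^2 .
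\]
Then $\gamma$ divides both $v$ and $t$ by $j$, its Euclidean derivative at $x$ has norm $1/j$, and
\begin{equation}\label{eq:near}
 |\gamma x-(a/c,0)|=|\gamma x^*-a/c|=\frac1{|c|\sqrt j}.
\end{equation}
Hence $H\setminus U$ maps the half-space $v\ge y/2$ into $0\le v\le 2/y$, while $UV$ exchanges the two sides of the plane $v=y/2$. By ping-pong, $\Gamma=H*_U\Gamma_\infty$, with fundamental polyhedron
\[
 |u|\le1/2,\qquad |z|^2+t^2\ge1,\qquad v\le y/2 .
\]
So $\Gamma$ is geometrically finite, with a single cusp $\infty$, of rank one. Its limit set lies in the strip $0\le v\le y$.

Fix a set $\mathcal R$ of representatives for the non-trivial cosets in $U\backslash H$, and let
\[
 \mathcal W=\{V\gamma_k\cdots V\gamma_1: k\ge1,\ \gamma_i\in\mathcal R\}.
\]
By the normal form in an amalgam, the set
\begin{equation}\label{eq:reps}
 \{1,V\}\sqcup\mathcal W\sqcup\mathcal WV
\end{equation}
represents $H\backslash\Gamma$ without repetition. With $V$ removed, it does the same for $\Gamma_\infty\backslash\Gamma$.

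Next we describe circles by Hermitian forms, as in \cite[Section 6]{Stange}. Let $\mathcal M\cong\ZZ^4$ be the lattice of forms
\[
 \ba(\xi_1,\xi_2)=\alpha\Nm(\xi_1)+\Im(\beta\xi_1\overline{\xi_2})/y+\alpha'\Nm(\xi_2),
 \qquad \alpha,\alpha'\in\ZZ,\ \beta\in\OK .
\]
The quadratic form $Q(\ba)=\Nm(\beta)+\Delta\alpha\alpha'$ has signature $(3,1)$ and is invariant under $\ba\mapsto\ba\circ\gamma$. Its bilinear form $\langle\ ,\ \rangle$, with values in $\frac12\ZZ$, is the \emph{Pedoe product}. If $Q(\ba)=1$ and $\alpha>0$, then $\ba(z,1)=0$ is a circle of reduced curvature $\alpha$. If its centre is $z_0$ and its radius is $r=1/(2y\alpha)$, then
\begin{equation}\label{eq:circle}
 y\,\ba(z,1)=\frac{|z-z_0|^2-r^2}{2r},\qquad
 Q(\ba-\ba')=\frac{|z_0-z_0'|^2-(r-r')^2}{rr'},
\end{equation}
where $\ba'$ is a second such form, with centre $z_0'$ and radius $r'$.

Put
\[
 \bb(\xi)=\Im(\xi_1\overline{\xi_2})/y,\qquad \bb_\gamma=\bb\circ\gamma,\qquad e(\gamma)=\langle\bb_\gamma,\bb\rangle .
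\]
The form $\bb_\gamma$ describes $\gamma^{-1}\widehat\RR$; for example $\bb_V(\xi)=\Nm(\xi_2)-\bb(\xi)$. The stabiliser of $\bb$ in $\Gamma$ is $H$, which acts on $\bb^\perp$ as it does on binary quadratic forms. The circles of a packing have disjoint interiors, so distinct forms $\bb_\gamma$ have Pedoe product at most $-1$.

Finally, let $D_\rho$ be the non-negative Laplacian on square-integrable functions $f:\HH^3\to E$ with $f(\gamma x)=\rho(\gamma)f(x)$, the integral being taken over $\Gamma\backslash\HH^3$. The spectrum of $X(\fq)$ is the union of the spectra of the $D_\rho$, over the irreducible representations of $\Gamma/\Gamma(\fq)$. We use the following results.
\begin{itemize}
\item The spectrum of $D_\rho$ below $1$ consists of finitely many eigenvalues of finite multiplicity, and the remaining spectrum of $X(\fq)$ is $[1,\infty)$ \cite{LP}.
\item The exponent of convergence of $\sum_{\gamma\in\Gamma}\|\gamma\|^{-2\sigma}$ is $\delta$. If $\delta>1$, the bottom of the spectrum of each $X(\fq)$ is the simple eigenvalue $\delta(2-\delta)$ \cite{Su84,Su87}.
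\item The box dimension of $\Lambda$ is $\delta$ \cite{SU}.
\item For a congruence subgroup of $H$, the spectrum of the Laplacian $D_2$ of $\HH^2$ on the orthogonal complement of the constants lies in $[3/16,\infty)$ \cite{Selberg}.
\end{itemize}

\section{A transfer operator}\label{sec:transfer}

Fix a congruence representation $(\rho,E)$. We first sum over the circles tangent to a single circle. This is where Selberg's theorem enters.

Let $f:\RR\to E$ satisfy $f(u+1)=\rho(T)f(u)$ and $\sup|f|+\operatorname{Lip}f\le1$. Extend it to $\HH^2$ by $\tilde f(u+iv)=\int f(u+vr)\phi(r)\,dr$, where $\phi$ is a fixed smooth probability density supported in $[-1,1]$. With Euclidean derivatives,
\begin{equation}\label{eq:moll}
 |\tilde f(u+iv)-f(u)|\le v,\qquad |\nabla\tilde f|\ll1,\qquad |\nabla^2\tilde f|\ll 1/v .
\end{equation}

\begin{lemma}\label{lem:modular}
For $\Im z\ge3$, the function
\[
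 \sum_{\gamma\in\mathcal R}\Im(\gamma z)^s\rho(\gamma)^{-1}\tilde f(\gamma z)-\frac{3}{\pi\kappa}\int_0^1Pf(u)\,du
\]
continues holomorphically from $\sigma>1$ to a neighbourhood of $\DD$. For $s\in\DD$, it and its gradient in $z$ are $O(\sqrt{\Im z})$.
\end{lemma}

\begin{proof}
Let $\theta$ be smooth, equal to $1$ on $(0,1/2]$ and to $0$ on $[1,\infty)$. Put $h_s=v^s\theta(v)\tilde f$ and $k_s=(D_2-s(1-s))h_s$. By \eqref{eq:moll}, $k_s=O(v^{\sigma+1})$. Form the Poincar\'e series
\[
 \mathcal H_s(z)=\sum_{\gamma\in U\backslash H}\rho(\gamma)^{-1}h_s(\gamma z),\qquad
 \mathcal K_s(z)=\sum_{\gamma\in U\backslash H}\rho(\gamma)^{-1}k_s(\gamma z).
\]
For $\Im z>2$, the first is the sum in the statement. For $a>1$, the sum of $\Im(\gamma z)^a$ over the cosets with $\Im\gamma z\le1$ is bounded in $z$. Hence $\mathcal H_s$ is bounded when $\sigma>1$, while $\mathcal K_s$ is holomorphic and $O(1)$ for $s$ near $\DD$.

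The modular surface has area $\pi/3$. So, for $\sigma>1$, unfolding shows that the projection of $\mathcal H_s$ to the constant functions is
\[
 \frac3\pi\int_0^1Pf(u)\,du\int_0^\infty v^{s-2}\theta(v)\,dv .
\]
The last integral is $1/\kappa$ plus an entire function. Let a superscript $0$ denote the component orthogonal to the constants. Then $(D_2-s(1-s))\mathcal H_s^0=\mathcal K_s^0$. Since $|s(1-s)|\le0.11<3/16$ on $\DD$, Selberg's theorem continues $\mathcal H^0_s$ to a neighbourhood of $\DD$, with $L^2$ norm $O(1)$.

The hyperbolic unit disc about $z$ covers each point of the modular surface $O(\Im z)$ times. On that disc, $\mathcal H_s^0$ therefore has $L^2$ norm $O(\sqrt{\Im z})$, and $\mathcal K_s^0=O(1)$. The interior gradient estimate for elliptic equations completes the proof.
\end{proof}

Let $\Omega=\{y/3\le v\le y,\ 0\le t\le1\}$, so that $V\gamma\Omega\subset\Omega$ for $\gamma\in\mathcal R$. Let $\mathcal B$ be the Banach space of Lipschitz functions $F:\Omega\to E$ with $F(Tx)=\rho(T)F(x)$, normed by $\sup|F|+\operatorname{Lip}F$ for the Euclidean metric. For $\sigma>1$, define
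\[
 L_sF(x)=\sum_{\gamma\in\mathcal R}j(\gamma,x)^{-s}\rho(V\gamma)^{-1}F(V\gamma x).
\]
Define also $\iota_s:E^H\to\mathcal B$ and $\ell:\mathcal B\to E^H$ by
\[
 (\iota_s\psi)(x)=(v^2+t^2)^{-s/2}\psi,\qquad
 \ell F=\frac3\pi\int_0^1P\rho(V)F(\tau-u,0)\,du .
\]
For $s\in\DD$, we have
\begin{equation}\label{eq:rank}
 \|\iota_s\|\ll y^{-\sigma},\qquad\|\ell\|\le1,\qquad \ell\iota_s=\eta y^{-\kappa}\omega(V).
\end{equation}

\begin{proposition}\label{prop:transfer}
We have $L_s=\kappa^{-1}\iota_s\ell+R_s$, where $R_s$ is holomorphic near $\DD$ and satisfies $\|R_s\|\ll y^{1/2-\sigma}$ on $\DD$.
\end{proposition}

\begin{proof}
Let $\|F\|\le1$, and put $f(u)=\rho(V)F(\tau-u,0)$. Then $f(u+1)=\rho(T)f(u)$. We split $L_sF(x)$ as
\[
 (\Im x^*)^{-s}\sum_{\gamma\in\mathcal R}\Im(\gamma x^*)^s\rho(\gamma)^{-1}\tilde f(\gamma x^*)
 +\sum_{\gamma\in\mathcal R}j^{-s}\rho(\gamma)^{-1}\left[\rho(V)F(V\gamma x)-\tilde f(\gamma x^*)\right].
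\]
By Lemma \ref{lem:modular}, the first term is $\kappa^{-1}\iota_s\ell F+O(y^{1/2-\sigma})$ in $\mathcal B$. By \eqref{eq:near} and \eqref{eq:moll}, both terms in the bracket are $f(a/c)+O(1/(|c|\sqrt j))$, and both have derivative $O(1/j)$. Also $|\nabla\log j|\ll1$. So the second sum converges in $\mathcal B$ near $\DD$, with norm
\[
 \ll\sum_{c\ge1}\frac1c\sum_{d\in\ZZ}(d^2+c^2y^2)^{-\sigma-1/2}\ll y^{-2\sigma}.\qedhere
\]
\end{proof}

In particular $\|R_s\|\le1/4$ on $\DD$, and we may define the holomorphic function
\[
 M(s)=\ell(1-R_s)^{-1}\iota_s\in\operatorname{End}(E^H).
\]
By \eqref{eq:rank},
\begin{equation}\label{eq:M}
 M(s)=\eta y^{-\kappa}\omega(V)+O(y^{1/2-2\sigma}).
\end{equation}
The usual formula for a perturbation of finite rank gives
\begin{gather}
 (1-L_s)^{-1}=(1-R_s)^{-1}+(1-R_s)^{-1}\iota_s\,(\kappa-M(s))^{-1}\,\ell(1-R_s)^{-1},\label{eq:inv}\\
 (1-L_s)^{-1}\iota_s=\kappa(1-R_s)^{-1}\iota_s\,(\kappa-M(s))^{-1}.\label{eq:inv2}
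\end{gather}

Fix $\kappa_1=C_1/y$, with the absolute constant $C_1$ chosen so that $\|\iota_s\|\le\kappa_1/8$ whenever $s\in\DD$ and $\sigma\ge1$. For such $s$,
\begin{equation}\label{eq:small}
 \|M(s)\|\le\kappa_1,\qquad\text{and}\qquad \|L_s\|\le1/2\ \text{ if }\ |\kappa|\ge\kappa_1/2 .
\end{equation}
Put $\sigma_1=1+\kappa_1$.

\section{Eigenvalues and Hausdorff dimension}\label{sec:eigen}

We now show that the matrix $M(s)$ detects the eigenvalues of $D_\rho$. When $x$ and $Vx$ both lie in $\Omega$, define $A_s(x):E^H\to E$ by
\[
 A_s(x)\psi=F(x)+\rho(V)F(Vx),\qquad F=(1-R_s)^{-1}\iota_s\psi .
\]
If $x=(iy/2,t)$ and $\sigma\ge1$, then Proposition \ref{prop:transfer} gives
\begin{equation}\label{eq:A}
 PA_s(x)=(y^2/4+t^2)^{-s/2}\left(1+\omega(V)+O(y^{-1/2})\right).
\end{equation}

\begin{proposition}\label{prop:crit}
We have $\delta<\sigma_1$. Furthermore:
\begin{enumerate}
\item If $s>1$ and $s(2-s)$ is an eigenvalue of $D_\rho$, then $s<\sigma_1$, $E^H\neq0$, and $\det(\kappa-M(s))=0$.
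\item Suppose that $\omega(V)\ge-1/2$. If $s\in\DD$, $\sigma>1$ and $\det(\kappa-M(s))=0$, then $s$ is real and $s(2-s)$ is an eigenvalue of $D_\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
The resolvent of the Laplacian of $\HH^3$ at $s(2-s)$ has kernel $e^{-\kappa d}/(4\pi\sinh d)$, where $d$ is hyperbolic distance. In coordinates this is
\[
 g_s(x,x')=\frac{(4tt')^s(d_++d_-)^{-2\kappa}}{8\pi d_+d_-},\qquad d_\pm^2=|z-z'|^2+(t\pm t')^2 .
\]
For $\sigma>\delta$, the resolvent of $D_\rho$ has kernel $G_s(x,x')=\sum_{\gamma\in\Gamma}\rho(\gamma)^{-1}g_s(\gamma x,x')$. Off the diagonal, this continues meromorphically to $\sigma>1$, with poles exactly at the real $s$ for which $s(2-s)$ is an eigenvalue. Each residue is a non-zero real analytic kernel, so it cannot vanish on an open set.

Take $x'$ near $(iy/2,y)$, and take $x\in\Omega\cap V\Omega$ with $t>0$. For $\psi\in E$, put
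\[
 \Phi_\psi(x)=t^{-s}\sum_{\gamma\in\Gamma_\infty}\rho(\gamma)^{-1}g_s(\gamma x,x')\psi .
\]
The formula for $g_s$ shows that $\Phi_\psi$ defines an element of $\mathcal B$, holomorphic in $s$, of norm $O(y^{1-\sigma}|\psi|)$. Summing over the representatives \eqref{eq:reps}, we find
\begin{equation}\label{eq:G}
 t^{-s}G_s(x,x')\psi=F(x)+\rho(V)F(Vx)-\Phi_\psi(x),\qquad F=\sum_{k\ge0}L_s^k\Phi_\psi .
\end{equation}
For $\rho=1$ and $s=1+\kappa_1/2$, this is a rearrangement of a series of positive terms, which converges by \eqref{eq:small}. So $\delta\le1+\kappa_1/2$. For general $\rho$, the identity \eqref{eq:G} continues meromorphically, with $F=(1-L_s)^{-1}\Phi_\psi$. Now (1) follows from \eqref{eq:inv}.

For (2), note that $|\kappa|\le\kappa_1$ by \eqref{eq:small}. Take $x=(iy/2,1)$, $x'=(iy/2,y)$ and $\psi\in E^H$. By \eqref{eq:inv} and \eqref{eq:G}, the function $PG_s(x,x')\psi$ differs by a holomorphic function from
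\begin{equation}\label{eq:three}
 PA_s(x)\;(\kappa-M(s))^{-1}\;\ell(1-R_s)^{-1}\Phi_\psi .
\end{equation}
Unfolding the sum over $\Gamma_\infty$ gives
\[
 \ell\Phi_\psi=c(s)(1+\omega(V))\psi,\qquad c(s)=\frac{3}{2\pi^2}\int_\RR\frac{y^s\,du}{(u^2+5y^2/4)^s},
\]
and $|c(s)|\asymp1$. Inserting $(1-R_s)^{-1}$ changes this by $O(y^{-1/2}|\psi|)$. Together with \eqref{eq:A}, this shows that both outer factors of \eqref{eq:three} are invertible on $E^H$. So the pole of the middle factor is a pole of $G_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Let $\rho=1$ or $\det$, so that $\omega(V)=1$ or $-1$, respectively. By \eqref{eq:M} and Rouch\'e's theorem, $\kappa-M(s)$ has exactly one zero in $\DD$. It satisfies $\kappa\ll y^{-9/10}$, and then \eqref{eq:M} gives $\kappa=\pm\eta+O(y^{-3/2})$. By Proposition \ref{prop:crit}, $D_{\det}$ has no eigenvalue below $1$, while $D_1$ has exactly one. That one must be the base eigenvalue, so $\delta=1+\eta+O(y^{-3/2})$.
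\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
If $\OK/\fq$ is cyclic, then $\SL_2(\ZZ)$ maps onto $\SL_2(\OK/\fq)$. So $1$ and $\det$ are the only irreducible representations of $\Gamma/\Gamma(\fq)$ with $E^H\ne0$. These have just been treated, and the others have no eigenvalue below $1$ by Proposition \ref{prop:crit}(1).
\end{proof}

\section{Circles modulo $p$}\label{sec:modp}

The error in \eqref{eq:M} does not decrease with the level. To improve it, we need to bound $\omega(\gamma)$ for every $\gamma$. The answer depends on whether the circle $\bb_\gamma$ is tangent to $\bb$ modulo $p$. The finite quadrics which appear have been studied in detail by Bannai, Hao and Song \cite{BHS}; we give direct proofs of what we need.

Let $p\nmid2\Delta$ be a large prime, let $G=\SL_2(\OK/p)$, and let $G^\pm=G\cup JG$.

\begin{lemma}\label{lem:modp}
Let $\rho$ be a representation of $G^\pm/\{\pm I\}$ without non-zero $G$-fixed vectors, or an irreducible representation of $\Gamma/\Gamma(p)$ other than $1$ and $\det$. Then
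\[
 \|\omega(\gamma)\|\le
 \begin{cases}
  O(p^{-1})&\text{if } e(\gamma)\not\equiv\pm1\pmod p,\\
  p^{-1/2}+O(p^{-1})&\text{if } \bb_\gamma\not\equiv\pm\bb\pmod p.
 \end{cases}
\]
\end{lemma}

\begin{proof}
Inducing to $G^\pm/\{\pm I\}$ reduces the second kind of representation to the first, by Frobenius reciprocity. Since $J$ normalises $H$ and $\bb\circ J=-\bb$, we may assume that $\gamma\in G$ and that $\rho$ is a non-trivial irreducible representation of $G$.

Let $Y$ be the quadric $Q=1$ in $\mathcal M/p\mathcal M$. It has $p^3-p$ or $p^3+p$ points, according as $p$ is split or inert. The stabiliser of $\bb$ in $G$ is $\SL_2(\FF_p)$, and comparing orders shows that $G$ is transitive on $Y$. Consider the $G$-equivariant operator on functions on $Y$ whose value at $\bb$ is the average over the $H$-orbit of $\bb_\gamma$. By Frobenius reciprocity, $\|\omega(\gamma)\|$ is at most its norm on functions of mean zero.

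For $c\in\FF_p$, let $S_c$ be the adjacency matrix of the relation $\langle\ba,\ba'\rangle=c$ on $Y$. Let $m$ be the largest norm of any $S_c$ on functions of mean zero. The $(\ba,\ba')$ entry of $S_c^2$ counts the points of $Y$ having product $c$ with both $\ba$ and $\ba'$. If $\ba'=\pm\ba$, it depends only on the sign and is $O(p^2)$. Otherwise, by Witt's theorem, it depends only on $e=\langle\ba,\ba'\rangle$, and it is $O(p)$ because $Y$ contains no plane. If $e\ne\pm1$, it is the number of representations of $1-2c^2/(1+e)$ by a non-degenerate binary form. This is $p\pm1$ unless $e=2c^2-1$. Hence $S_c^2$ is $p$ times the all-ones matrix, plus $\sum_e\alpha_eS_e$ with $\sum|\alpha_e|\ll p$, plus a matrix of norm $O(p^2)$. Therefore $m^2\ll pm+p^2$, and so $m\ll p$.

Suppose that $c=e(\gamma)\not\equiv\pm1$. Binary quadratic forms of a given non-zero discriminant make up one orbit of $\SL_2(\FF_p)$, of size $p^2\pm p$. So our averaging operator is $S_c/(p^2\pm p)$, which gives the first bound.

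In the remaining case, after changing sign, $\bb_\gamma=\bb+\mathbf n$ for a non-zero isotropic $\mathbf n\in\bb^\perp$. The $H$-orbit of $\mathbf n$ meets each of the $p+1$ isotropic lines of $\bb^\perp$ in a coset of the non-zero squares. So the averaging operator is $(S_1-1+B)/(p^2-1)$, where $B$ is a sum of blocks, one for each line contained in $Y$. In an affine coordinate $k$ on the line, the block is the matrix of Legendre symbols $\bigl(\frac{k'-k}{p}\bigr)$, with its rows multiplied by signs. Its norm is $\sqrt p$, the modulus of the Gauss sum. Every point of $Y$ lies on $p+1$ lines, so $\|B\|\le(p+1)\sqrt p$. This gives the second bound.
\end{proof}

\section{The congruence tower}\label{sec:tower}

To the right of $\delta$, we can express $M(s)$ in terms of a convergent sum over circles. We will bound it there, and carry the bound to $s=1$ by the maximum principle.

For $w\in\mathcal W$, the circle $w^{-1}\widehat\RR$ lies in the strip $0\le v\le2/y$. Write $z_w$ and $r_w$ for its centre and radius. For each $w$ with $0\le\Re z_w<1$, choose $m\in\ZZ$ with $0\le\Re(T^mw\infty)<1$, and let $\Gamma^*$ be the set of the resulting elements $\gamma=T^mwV$. We claim that
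\begin{equation}\label{eq:size}
 \|\gamma\|^2\asymp 1/r_w\asymp|e(\gamma)|,\qquad |e(\gamma)|>1 .
\end{equation}
Indeed, $T^mw$ and its inverse both take $\infty$ to a bounded set, so $\|\gamma\|\asymp|c|$, where $c$ is the lower left entry of $w$. Next, $1/(2r_w)=|c|^2\Im(w\infty)$, and $y/3\le\Im(w\infty)\le y$. Finally, $e(\gamma)=\langle\bb_w,\bb_V\rangle=(\Im z_w-y)/r_w$.

For $s\in\DD$ with $\sigma\ge\sigma_1$, put $N(s)=\ell(1-L_s)^{-1}\iota_s$. By \eqref{eq:inv2}, $N=\kappa M(\kappa-M)^{-1}$. So
\begin{equation}\label{eq:MN}
 M=\kappa N(\kappa+N)^{-1}=N+O(\|N\|^2)\qquad\text{if }\|N\|\le\kappa_1/2 .
\end{equation}
Since $\Im(wz)/|w'(z)|=y\,\bb_w(z,1)$, expanding the geometric series gives
\begin{equation}\label{eq:series}
 \left((1-L_s)^{-1}\iota_s\psi\right)(z,0)=\sum_{w\in\{1\}\cup\mathcal W}\left(y\,\bb_w(z,1)\right)^{-s}\rho(w)^{-1}\psi .
\end{equation}
Apply $\ell$, and collect the integer translates of each circle, which have the same value of $\omega(Vw^{-1})$. This unfolds the integral in $\ell$ to the whole line $v=y$. By \eqref{eq:circle} and \eqref{eq:size}, we obtain
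\begin{equation}\label{eq:N}
 \|N(s)-\eta y^{-\kappa}\omega(V)\|\ll\sum_{\gamma\in\Gamma^*}\|\gamma\|^{-2\sigma_1}\|\omega(\gamma)\| .
\end{equation}

The next lemma is a case of the two-constants theorem.

\begin{lemma}\label{lem:two}
Let $F$ be a holomorphic matrix-valued function near $\DD$. Suppose that $\|F\|\le1$ on $\DD$, and that $\|F\|\le\varepsilon<1$ on the part of $\DD$ with $\sigma\ge\sigma_1$. Then $\|F(s)\|\le\varepsilon^{0.999}$ for $|\kappa|\le\kappa_1$.
\end{lemma}

\begin{proof}
Write $\sigma_1-s=a+ia'$. The harmonic function $h=400(a-a^2+a'^2)$ is non-negative on $\DD\cap\{\sigma\le\sigma_1\}$, and is at least $1$ on the circular part of the boundary of this region. By the maximum principle, $\log\|F\|\le(1-h)\log\varepsilon$ in the region. For $|\kappa|\le\kappa_1$ we have $h\le 0.001$, as $y$ is large.
\end{proof}

\begin{lemma}\label{lem:compact}
Fix $\gamma\in\Gamma^*\cup\{V\}$ and $\varepsilon>0$. Only finitely many irreducible congruence representations satisfy $\|\omega(\gamma)\|>\varepsilon$.
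\end{lemma}

\begin{proof}
Let $\widehat{\mathcal O}_K$ be the profinite completion of $\OK$. Every irreducible congruence representation occurs in the regular representation of $\{g\in\GL_2(\widehat{\mathcal O}_K):\det g=\pm1\}$. So it suffices to show that $\omega(\gamma)$ is a compact operator there. Multiplying by $J$ if necessary, we may assume that $\gamma\in\SL_2(\OK)$, and work on $L^2(\SL_2(\widehat{\mathcal O}_K))$. Then $\omega(\gamma)$ is a tensor product of local operators $\omega_p$, each of norm $1$ and fixing the constants. We must show that each $\omega_p$ is compact, and that its norm on functions of mean zero tends to $0$ as $p\to\infty$.

Let $\mathbf G=\operatorname{Res}_{K/\QQ}\SL_2$ and $\mathbf H=\SL_2$. The quotient of their Lie algebras is irreducible under $\mathbf H$, and $\gamma$ does not normalise $\mathbf H$ because $\bb_\gamma\ne\pm\bb$. So $\mathbf H$ and $\gamma\mathbf H\gamma^{-1}$ generate $\mathbf G$. By \cite[Proposition 2.2]{Borel}, there is an $m$ for which the map
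\[
 \mathbf H^{2m}\to\mathbf G,\qquad (h_1,\dots,h_{2m})\mapsto h_1(\gamma h_2\gamma^{-1})\cdots h_{2m-1}(\gamma h_{2m}\gamma^{-1})
\]
is dominant. It is then a submersion outside a proper subvariety. The operator $(\omega_p\omega_p^*)^m$ is the product of $P$ with convolution by the image of Haar measure on $\mathbf H(\ZZ_p)^{2m}$. That image is absolutely continuous, so $\omega_p$ is compact.

For large $p$, the map is a submersion modulo $p$ at all but a proportion $O_\gamma(1/p)$ of the points of $\mathbf H(\FF_p)^{2m}$. By Hensel's lemma, the residue class of each such point maps uniformly onto a residue class modulo $p$. Hence $\|\omega_p\|^{2m}\ll_\gamma 1/p$ on the orthogonal complement of the functions on $\SL_2(\OK/p)$. On functions of mean zero on that finite group, Lemma \ref{lem:modp} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $\rho$ run through a sequence of distinct irreducible congruence representations. By Lemma \ref{lem:compact}, \eqref{eq:N} and dominated convergence, $N(s)\to0$ uniformly on the part of $\DD$ with $\sigma\ge\sigma_1$. By \eqref{eq:MN}, so does $M(s)$. By \eqref{eq:M} and Lemma \ref{lem:two}, $M(s)\to0$ uniformly for $|\kappa|\le\kappa_1$. If $1-\kappa^2$ is an eigenvalue of $D_\rho$ with $\kappa>0$, then Proposition \ref{prop:crit} gives $\kappa\le\|M(s)\|$. So only finitely many $\rho$ have an eigenvalue below $1-\varepsilon$. Choose $\fq_0$ so that all of these are trivial on $\Gamma(\fq_0)$.
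\end{proof}

\section{Accidental tangencies}

No circle $\bb_\gamma$ with $\gamma\in\Gamma^*$ is equal or tangent to $\bb$, but it may become so modulo $p$. These circles are the ones for which Lemma \ref{lem:modp} is weak, and we now show that they are rare. Throughout, $p$ is large in terms of $K$.

The first lemma uses the passage from a congruence modulo $p$ to one modulo $p^2$, as in \cite{SX}; compare also the shadow packing argument of \cite{Lutsko}.

\begin{lemma}\label{lem:equal}
The sum of $\|\gamma\|^{-2\sigma_1}$ over the $\gamma\in\Gamma^*$ with $\bb_\gamma\equiv\pm\bb\pmod p$ is $O(p^{-1})$.
\end{lemma}

\begin{proof}
Fix the sign. For $\gamma=T^mwV$, the condition reads $\bb_w\equiv\pm\bb_V$. So $p$ divides the reduced curvature of $\bb_w$, and $pr_w<1$. If $w\ne w'$ both satisfy the condition, then $Q(\bb_w-\bb_{w'})=2-2\langle\bb_w,\bb_{w'}\rangle$ is a positive multiple of $p^2$. By \eqref{eq:circle}, $|z_w-z_{w'}|\ge p\sqrt{r_wr_{w'}}$.

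Fix $\delta'$ with $\delta<\delta'<\sigma_1$. The circles lie in a bounded part of $\Lambda$, which has box dimension $\delta$. So the number of them with $r\le r_w<2r$ is $O((pr)^{-\delta'})$. By \eqref{eq:size}, the sum is $\ll\sum_r r^{\sigma_1}(pr)^{-\delta'}\ll p^{-1}$, where $r$ runs over the powers of $1/2$.
\end{proof}

The second lemma rests on a device familiar from the work of Bourgain and Gamburd: a relation modulo $p$ among small integer vectors already holds over $\ZZ$.

\begin{lemma}\label{lem:tangent}
The sum of $\|\gamma\|^{-2\sigma_1}$ over the $\gamma\in\Gamma^*$ with $e(\gamma)\equiv\pm1\pmod p$ is $O(p^{-1/42})$.
\end{lemma}

\begin{proof}
Put $Z=p^{1/7}$ and $o=(0,1)\in\HH^3$, so that $\|\gamma\|^2=2\cosh d(o,\gamma o)$. By \eqref{eq:size}, the congruence forces $\|\gamma\|^2\gg p$. So the geodesic segment $[o,\gamma o]$ has length at least $7\log Z-O(1)$. It lies in the convex hull of $\Lambda$. By geometric finiteness, every point of this hull outside the translates of the horoball $\{t>2\}$ is within bounded distance of $\Gamma o$.

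Suppose first that the segment spends time at least $\log Z$ in one of these horoballs. Approximating its points of entry and exit by orbit points, we get
\[
 \gamma=\gamma_1T^n\gamma_2,\qquad \|\gamma\|\asymp\|\gamma_1\|\,|n|\,\|\gamma_2\|,\qquad n^2\gg Z .
\]
Since $\sigma_1>\delta$, the sums over $\gamma_1$ and $\gamma_2$ converge. These $\gamma$ therefore contribute $O(Z^{-1/2})$.

Otherwise we may cut the segment outside the horoballs, at distance between $\log Z$ and $2\log Z$ from each end. This gives
\[
 \gamma=\gamma_1\gamma_2\gamma_3,\qquad \|\gamma\|\asymp\|\gamma_1\|\|\gamma_2\|\|\gamma_3\|,\qquad Z\ll\|\gamma_1\|^2,\|\gamma_3\|^2\ll Z^2 .
\]
Put $\ba=\bb_{\gamma_1}$ and $\ba'=\bb_{\gamma_3^{-1}}$, so that $e(\gamma)=\langle\ba\circ\gamma_2,\ba'\rangle$. Fix a norm on $\mathcal M\otimes\RR$. We always have $|\bb_g|\ll\|g\|^2$, whereas \eqref{eq:size} gives $|\ba|\,\|\gamma_2\|^2|\ba'|\gg\|\gamma\|^2$. It follows that $|\ba|\asymp\|\gamma_1\|^2$ and $|\ba'|\asymp\|\gamma_3\|^2$.

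Let $\Pi$ be the hyperbolic plane over $\widehat\RR$. Since $|\bb_g|\asymp\cosh d(go,\Pi)$, the condition $|\bb_g|\asymp\|g\|^2$ says that $go$ projects to a bounded part of $\Pi$. This holds for only boundedly many elements of each coset $Hg$. So $\ba$ and $\ba'$ determine $\gamma_1$ and $\gamma_3$ up to $O(1)$ choices.

Let $\mu$ give mass $|\ba|^{-\sigma_1}$ to each vector that arises as $\ba$ or $\ba'$. It has total mass $O(1)$, and is supported on $Z\ll|\ba|\ll Z^2$. As the sum over $\gamma_2$ converges, it suffices to show, uniformly in $\gamma_2$ and in the sign $\epsilon=\pm1$, that
\[
 S:=(\mu\times\mu)\{(\ba,\ba'):\langle\ba\circ\gamma_2,\ba'\rangle\equiv\epsilon \bmod p\}\ll Z^{-1/6}.
\]
By Cauchy--Schwarz,
\[
 S^2\ll\sum_{\ba_1,\ba_2}\mu(\ba_1)\mu(\ba_2)\;\mu\{\ba':\langle\ba_1\circ\gamma_2,\ba'\rangle\equiv\langle\ba_2\circ\gamma_2,\ba'\rangle\equiv\epsilon\}.
\]
The terms with $\ba_1=\pm\ba_2$ contribute $O(1/Z)$. In every other term, $\ba_1\not\equiv\pm\ba_2$ because $Z^2=o(p)$. As $Q(\ba_i)=1$, the two vectors are independent modulo $p$, so the solutions $\ba'$ lie in an affine plane modulo $p$. The $3\times3$ minors formed from their differences are divisible by $p$ and are $O(Z^6)=o(p)$. They therefore vanish, and the solutions lie in a real affine plane.

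This plane meets the quadric $Q=1$ in a conic, since $Q$ has signature $(3,1)$. No three solutions are collinear, for otherwise their line would lie in the quadric, and their Pedoe products would be $1$. So a degenerate conic carries at most four solutions. For a non-degenerate conic, project the plane injectively to a coordinate plane. By Jarn\'ik's theorem \cite{Jarnik}, a strictly convex arc of length $O(R)$ contains $O(R^{2/3})$ lattice points. Hence there are $O(R^{2/3})$ solutions with $|\ba'|\le R$. Summing over dyadic $R\gg Z$, we see that their mass is $O(Z^{-1/3})$. Thus $S^2\ll Z^{-1/3}$, as required.
\end{proof}

\section{The first eigenvalue at prime level}\label{sec:prime}

\begin{proposition}\label{prop:Mp}
Let $p$ be large, and let $\rho$ be as in Lemma \ref{lem:modp}. For $|\kappa|\le\kappa_1$,
\[
 M(s)=\eta y^{-\kappa}\omega(V)+O(p^{-1/2-1/50}).
\]
\end{proposition}

\begin{proof}
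By Lemmas \ref{lem:modp}, \ref{lem:equal} and \ref{lem:tangent}, the right side of \eqref{eq:N} is $O(p^{-1/2-1/42})$. In particular $\|N(s)\|\ll p^{-1/2}$. By \eqref{eq:MN}, we have $M(s)-\eta y^{-\kappa}\omega(V)\ll p^{-1/2-1/42}$ on the part of $\DD$ with $\sigma\ge\sigma_1$. Now apply Lemma \ref{lem:two}, using \eqref{eq:M}.
\end{proof}

We also need a representation in which the bound $p^{-1/2}$ of Lemma \ref{lem:modp} is attained. Let $\chi$ be the Legendre symbol modulo $p$. Let $E_\chi$ be the space of functions $\psi$ on unimodular vectors $\xi\in(\OK/p)^2$ such that
\[
 \psi(a\xi)=\chi(\Nm a)\psi(\xi)\qquad\text{for all }a\in(\OK/p)^\times .
\]
The group $G^\pm$ acts by $(\rho_\chi(g)\psi)(\xi)=\psi(g^{-1}\xi)$, preserving the norm obtained by summing $|\psi|^2$ over $\PP^1(\OK/p)$. There is no non-zero $G$-fixed vector, because $G$ is transitive on unimodular vectors and $\chi\circ\Nm$ is non-trivial.

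\begin{lemma}\label{lem:chi}
The space $E_\chi^H$ has an orthonormal basis of two vectors, the first proportional to $\chi\circ\bb$, in which
\[
 \omega(V)=p^{-1/2}\begin{pmatrix}0&1\\1&0\end{pmatrix}+O(p^{-3/4}).
\]
\end{lemma}

\begin{proof}
Whether $p$ is split or inert, $\SL_2(\FF_p)$ has two orbits on $\PP^1(\OK/p)$. One is $\PP^1(\FF_p)$, which is the zero set of $\bb$, and the other has $p^2\pm p$ points. So $E_\chi^H$ is spanned by $\psi_1=\chi\circ\bb$ and by the function $\psi_2$ which is supported on $\PP^1(\FF_p)$ and equal to $1$ on $\FF_p^2\setminus\{0\}$. These are orthogonal, with $|\psi_1|^2=p^2\pm p$ and $|\psi_2|^2=p+1$.

For $\xi\in\FF_p^2$ we have $\bb(V\xi)=\xi_2^2$. So the inner product of $\rho_\chi(V)\psi_1$ with $\psi_2$ is $p$. After normalising, the off-diagonal entries of $\omega(V)$ are $p^{-1/2}(1+O(1/p))$. Each column has length at most $p^{-1/2}+O(1/p)$ by Lemma \ref{lem:modp}, so the diagonal entries are $O(p^{-3/4})$.
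\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
We saw in Section \ref{sec:eigen} that the characters $1$ and $\det$ contribute only the base eigenvalue. Let $\rho$ be as in Lemma \ref{lem:modp}, and let $s\in\DD$ be a zero of $\det(\kappa-M(s))$ with $\sigma>1$. Then $|\kappa|\le\|M(s)\|\le\kappa_1$. Proposition \ref{prop:Mp} and Lemma \ref{lem:modp} give
\[
 |\kappa|\le\eta p^{-1/2}\left(1+O(p^{-1/50})\right).
\]
By Proposition \ref{prop:crit}(1), this proves the required lower bound for $\lambda_1(p)$.

Now take $\rho=\rho_\chi$. For $|\kappa|\le2\eta p^{-1/2}$, Proposition \ref{prop:Mp} and Lemma \ref{lem:chi} give
\begin{equation}\label{eq:2x2}
 M(s)=\eta p^{-1/2}\begin{pmatrix}0&1\\1&0\end{pmatrix}+O(p^{-1/2-1/50}),
\end{equation}
and so $\det(\kappa-M(s))=\kappa^2-\eta^2/p+O(p^{-1-1/50})$. By Rouch\'e's theorem, this determinant has exactly one zero $s_p$ with $\sigma>1$. It is simple, and
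\[
 s_p=1+\eta p^{-1/2}\left(1+O(p^{-1/50})\right).
\]
By Proposition \ref{prop:crit}(2), $s_p$ is real and $s_p(2-s_p)$ is an eigenvalue on $X(p)$. For large $p$ it is not the base eigenvalue. Since $\eta^2=36/(\pi^2|\Delta|)$, the theorem follows.
\end{proof}

\section{Curvatures and the Legendre symbol}\label{sec:curv}

The vector $\psi_1=\chi\circ\bb$ records the Legendre symbol of the reduced curvature. This allows us to read the eigenvalue just found as a pole of a Dirichlet series.

\begin{proof}[Proof of Theorem \ref{thm:bias}]
Take $\rho=\rho_\chi$. For $y/3\le\Im z\le2y/3$, consider the $E_\chi$-valued series
\[
 \mathcal E_s(z)=\sum_{\gamma\in H\backslash\Gamma}\left(y\,\bb_\gamma(z,1)\right)^{-s}\rho(\gamma)^{-1}\psi_1 .
\]
By \eqref{eq:reps}, \eqref{eq:series} and \eqref{eq:inv2}, it converges absolutely for $s\in\DD$ with $\sigma\ge\sigma_1$, and
\[
 \mathcal E_s(z)=\kappa\,A_s(z,0)\,(\kappa-M(s))^{-1}\psi_1 .
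\]
This continues $\mathcal E_s(z)$ to $\DD$, with $s_p$ as the only possible pole in $\sigma>1$. By \eqref{eq:2x2}, every entry of the adjugate of $\kappa-M(s)$ at $s_p$ is $(1+o(1))\eta p^{-1/2}$. So $(\kappa-M(s))^{-1}\psi_1$ has a non-zero residue there. By \eqref{eq:A}, so does $\mathcal E_s(iy/2)$. The residue is continuous in $z$. Hence there are a unimodular vector $\xi$ modulo $p$ and a neighbourhood $\mathcal U$ of $iy/2$ such that $\mathcal E_s(z)(\xi)$ has a pole at $s_p$ for every $z\in\mathcal U$.

The reduction map $\SL_2(\OK)\to G$ is onto, and its kernel is a lattice, whose orbits in $\widehat\CC$ are dense. So there are matrices $g\in\SL_2(\OK)$ with first column $(\alpha,\beta)\equiv\xi\pmod p$, with $\alpha/\beta\in\mathcal U$, and with $\Nm\beta$ arbitrarily large. The circles $g^{-1}\gamma^{-1}\widehat\RR$, for $\gamma\in H\backslash\Gamma$, form a $K$-Apollonian packing $\mathcal P$. It is bounded because $\alpha/\beta\notin\Lambda$. Its reduced curvatures are the integers
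\[
 \bb_\gamma(\alpha,\beta)=\Nm(\beta)\,\bb_\gamma(\alpha/\beta,1)\gg\Nm\beta,
\]
so infinitely many non-congruent packings arise. Since $(\rho(\gamma)^{-1}\psi_1)(\xi)=\chi(\bb_\gamma(\xi))$, we have
\[
 \sum_{C\in\mathcal P}\chi(b(C))\,b(C)^{-s}=\left(y/\Nm\beta\right)^s\,\mathcal E_s(\alpha/\beta)(\xi),
\]
which proves the statement about poles. Finally, if the partial sums of $\chi(b(C))$ were $o(n^{s_p})$, then by partial summation the series would converge for $s>s_p$ and be $o(1/(s-s_p))$ as $s\to s_p^+$. This contradicts the existence of the pole.
\end{proof}

\end{document}
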